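\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\Sim}{\mathrm{Sim}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}

\title{Local Similarities, Sofic Approximations,\\ and Measure Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

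\begin{abstract}
The local similarities of a compact ultrametric space form a locally compact group. This group is shown to be sofic whenever it is unimodular. In particular, Neretin's groups are sofic, although they have no lattices and no non-trivial invariant random subgroups. This answers a question of Bowen and Burton.

It is also proved that if all small balls of a perfect space are similar to one another, then the group is measure equivalent to Thompson's group $V$. All Higman--Thompson groups $V_{d,r}$ and all Neretin groups $\cn_{d,r}$ therefore lie in a single measure equivalence class.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

The subject of this paper is the group $LS(X)$ of local similarities of a compact ultrametric space $X$. Hughes \cite{Hug} studied such groups through groupoid $C^*$-algebras, under a hypothesis of local rigidity. For arbitrary $X$, the group $LS(X)$ is totally disconnected and locally compact, and it is discrete exactly when $X$ is locally rigid.

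The two basic spaces of \cite{Hug} serve as our guiding examples. The Fibonacci space is rigid, and its local similarity group is Thompson's group $V$. The end space of the Cantor tree is not locally rigid, and its local similarity group is a Neretin group. We ask how much of the difference between these two groups can be detected by finite approximations or by measure theory. The answers are described in Sections~\ref{sub:sofic} and~\ref{sub:me}.

Both answers are proved for \emph{compact similarity structures} (Definition~\ref{def:sim}). Such a structure specifies which similarities between balls are allowed, and it determines a locally compact group.

\subsection{Sofic approximations}\label{sub:sofic}

Bowen and Burton \cite{BoB} extended the notion of soficity to locally compact groups. They showed that sofic groups are unimodular and that a group with a sofic lattice is sofic. The Neretin groups $\cn_{d,r}$ are unimodular, but they contain no lattice \cite{BCGM} and have no non-trivial invariant random subgroup \cite{Zhe}. Thus the usual sources of approximations are missing, and the soficity of Neretin's group is left as a problem in \cite{BoB}.

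\begin{theorem}\label{thm:sofic}
Let $X$ be a compact ultrametric space.
\begin{enumerate}
\item The group of a compact similarity structure on $X$ is sofic if and only if it is unimodular.
\item In particular, $LS(X)$ is sofic if and only if it is unimodular.
\item The Neretin groups $\cn_{d,r}$ are sofic for all $d\geq2$ and $r\geq1$.
\end{enumerate}
\end{theorem}

The closest earlier result is the recent theorem of Chaudkhari, Juschenko and Muliarchyk \cite{CJM} that the discrete groups $F$, $T$ and $V$ are sofic. Our proof does not use that theorem. What is new here is the non-discrete case, for an arbitrary space $X$. As an application, the von Neumann algebras of these groups embed in Connes's sense (Corollary~\ref{cor:connes}). For Neretin's groups, these algebras are the factors studied by Morando \cite{Mor}.

\subsection{Measure equivalence}\label{sub:me}

A similarity structure is \emph{homogeneous} if all sufficiently small balls are equivalent under it and are not single points.

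\begin{theorem}\label{thm:me}
The group of a homogeneous compact similarity structure is unimodular and is measure equivalent to Thompson's group $V$. In particular, the following groups are all measure equivalent to one another:
\begin{enumerate}
\item the Higman--Thompson groups $V_{d,r}$, for $d\geq2$ and $r\geq1$;
\item the Neretin groups $\cn_{d,r}$, for $d\geq2$ and $r\geq1$;
\item the local similarity groups of the Fibonacci space and of the end space of the Cantor tree.
\end{enumerate}
\end{theorem}

The degree $d$ is an isomorphism invariant of $V_{d,r}$ by Higman \cite{Hig}, so the theorem identifies infinitely many non-isomorphic groups. It also shows that a simple, compactly generated group without lattices can be measure equivalent to a finitely presented simple group.

\subsection{Guide}

Section~\ref{sec:groups} introduces the groups, and Section~\ref{sec:rec} states the results that are quoted from the literature.

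Theorem~\ref{thm:sofic} is proved in Sections~\ref{sec:tables} and~\ref{sec:sofic}. The idea is borrowed from the hash tables of computer science. Instead of storing an infinite tree, one gives each ball a name and stores the names of its children in a finite table, under the name of the ball.

Theorem~\ref{thm:me} is proved in Sections~\ref{sec:reg} and~\ref{sec:flex}. There a labelled tree is cut into rays and written in the Ulam--Harris form familiar from branching processes. Extra data are then hidden along the rays by a Hilbert hotel shift.

We write $\bn=\{1,2,\dots\}$ and $[q]=\{1,\dots,q\}$, and ``p.m.p.'' means probability measure preserving.

\section{Local similarity groups}\label{sec:groups}

Let $X$ be a non-empty compact ultrametric space. By a \emph{ball} we mean an open ball. Balls are compact, two balls are nested or disjoint, and each ball lies in only finitely many others. A ball $B$ with more than one point is the disjoint union of its maximal proper sub-balls. There are finitely many of these, and at least two; they are the \emph{children} of $B$.

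A \emph{partition} always means a partition of $X$ into balls. Each partition is obtained from $\{X\}$ by repeatedly replacing a ball by its children. A ball is \emph{above} a partition if it properly contains one of its members. The partition into balls of radius $1/n$ is denoted $\cp_n$.

The following definition is a locally compact version of the finite similarity structures of Hughes \cite{Hug2}.

\begin{definition}\label{def:sim}
A \emph{compact similarity structure} assigns to each pair of balls $B,B'$ a set $\Sim(B,B')$ of similarities from $B$ onto $B'$, subject to three conditions.
\begin{enumerate}
\item The collection contains the identity maps and is closed under inverses, compositions and restrictions to sub-balls.
\item $K_B=\Sim(B,B)$ is a closed subgroup of $Isom(B)$.
\item If $B$ has children $B_1,\dots,B_n$, then $K_B\cap\prod_jK_{B_j}$ has finite index in $\prod_jK_{B_j}$.
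\end{enumerate}
A partition $\cp$ is \emph{adapted} to a homeomorphism $g$ of $X$ if, for each $B\in\cp$, the image $gB$ is a ball and $g|B\in\Sim(B,gB)$. The \emph{group $G$ of the structure} consists of the homeomorphisms that have an adapted partition. Two balls have the same \emph{type} if $\Sim(B,B')\neq\emptyset$.
\end{definition}

Write $K=K_X$ and $K_\cp=\prod_{B\in\cp}K_B$. The structure is \emph{homogeneous} if there is a partition $\cp_0$ such that all balls contained in members of $\cp_0$ have one type and have more than one point.

\begin{lemma}\label{lem:top}
The group $G$ has a second countable, locally compact group topology in which every $K_\cp$ is a compact open subgroup. If the structure is homogeneous, then $G$ is unimodular.
\end{lemma}

\begin{proof}
Let $\cp'$ be obtained from $\cp$ by replacing a ball $B$ by its children. Then $K_\cp\cap K_{\cp'}$ is closed and of finite index in both $K_\cp$ and $K_{\cp'}$. By induction, $K\cap K_\cp$ is open in both $K$ and $K_\cp$, for every $\cp$. If $\cp$ is adapted to $g$, then conjugation by $g$ is an isomorphism of topological groups $K_\cp\to K_{g\cp}$. This gives the group topology. The coset $gK_\cp$ is determined by the map $B\mapsto gB$ on $\cp$, so $G/K$ is countable.

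The ratio of the Haar measures of $K_{\cp'}$ and $K_\cp$ depends only on the type of $B$. In the homogeneous case, the measure of $K_\cp$ therefore depends only on $|\cp|$, for $\cp$ refining $\cp_0$. Since $|g\cp|=|\cp|$, conjugation preserves Haar measure.
\end{proof}

\begin{example}\label{ex:main}
\begin{enumerate}
\item All similarities between balls form a compact similarity structure, because an isometry of a ball extends by the identity to any larger ball. Its group is $LS(X)$. This group is discrete if and only if $Isom(X)$ is finite, which by \cite{Hug} is equivalent to local rigidity.
\item Let $X_{d,r}$ consist of $r$ copies of the end space of the infinite $d$-ary tree, at mutual distance $2$. The prefix replacements, together with the identity of $X_{d,r}$, form a structure whose group is $V_{d,r}$. Here $V=V_{2,1}$, and the isomorphism class of $V_{d,r}$ is unchanged when $d-1$ is added to $r$. The Neretin group is $\cn_{d,r}=LS(X_{d,r})$. Both structures are homogeneous.
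\item A ball in the Fibonacci space is given by a prefix that is empty or ends in $0$. Its children are obtained by appending $0$ and $10$, and they have different diameters. Hence the only similarities between balls are the prefix replacements, and the local similarity group is $V$.
\item Let $H$ be a closed self-similar group of automorphisms of the $d$-ary tree such that $H\cap H^d$ has finite index in $H^d$. Prefix replacements composed with elements of $H$ form a homogeneous structure. This includes groups considered by Caprace and De Medts \cite{CDM} and by Le Boudec \cite{LeB}.
\end{enumerate}
\end{example}

\section{Recollections on soficity and measure equivalence}\label{sec:rec}

\subsection{Sofic groups}

The definitions in this subsection are those of \cite{BoB}. Let $G$ be second countable and locally compact. A \emph{local $G$-space} is a second countable, locally compact Hausdorff space $M$ with a continuous map $(p,g)\mapsto p\cdot g\in M$, defined on an open subset of $M\times G$, such that:
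\begin{enumerate}
\item $p\cdot1=p$ for all $p$;
\item if $p\cdot g$ is defined, then $(p\cdot g)\cdot g^{-1}$ is defined and equals $p$;
\item $(p\cdot g)\cdot h=p\cdot gh$ whenever both sides are defined;
\item for each $p$, the map $g\mapsto p\cdot g$ takes some neighborhood of $1$ homeomorphically onto an open neighborhood of $p$.
\end{enumerate}
The charts in (4) carry Haar measure to a measure $\vol$ on $M$.

Let $U$ be a relatively compact open neighborhood of $1$. The set $M[U]$ consists of those $p$ with two properties. First, $g\mapsto p\cdot g$ is a homeomorphism from $U$ onto an open set. Second, both sides of (3) are defined whenever $g,h,gh\in U$.

The group $G$ is \emph{sofic} if, for all $U$ and all $\epsilon>0$, there is a local $G$-space with $0<\vol(M)<\infty$ and $\vol(M[U])\geq(1-\epsilon)\vol(M)$. Sofic groups are unimodular, and for countable groups this is the usual notion \cite{BoB}.

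\subsection{Equivalence relations}

All relations below are countable Borel equivalence relations on standard measure spaces, and null sets are ignored. Two p.m.p. relations are \emph{stably isomorphic} if their products with the full relation on $\bn$ are isomorphic by a map that multiplies the measure by a constant. A relation is stably isomorphic to its restriction to any set that meets almost every class. An \emph{extension} is a measure preserving factor map that is bijective on each class.

Suppose that a unimodular group $G$ has a free p.m.p. action on $\Omega$, and let $K$ be a compact open subgroup. The $G$-orbits define a p.m.p. relation on $\Omega/K$, which is a \emph{cross-section relation} of the action. Measure equivalence of unimodular groups, defined in \cite{BFS}, is an equivalence relation and has the following description.

\begin{fact}[\cite{KKR}]\label{fact:kkr}
Two unimodular, second countable, locally compact groups are measure equivalent if and only if they have free p.m.p. actions with stably isomorphic cross-section relations.
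\end{fact}

In \cite{KKR} the actions are taken to be ergodic. This makes no difference, since a stable isomorphism matches ergodic components.

\begin{fact}[see \cite{KeM}]\label{fact:dye}
\begin{enumerate}
\item In an ergodic p.m.p. relation, any two sets of equal measure are matched by a measure preserving bijection that sends each point to an equivalent point.
\item {\rm(Dye)} Any two ergodic hyperfinite p.m.p. relations with infinite classes are isomorphic.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:lift}
Let $\Gamma$ be a countable group with a free p.m.p. action on $Z$. Suppose that a cross-section relation of $G$ is an extension of a relation that is stably isomorphic to the orbit relation of $\Gamma$ on $Z$. Then $G$ and $\Gamma$ are measure equivalent.
\end{lemma}

\begin{proof}
Let $Y$ be the cross-section. The hypothesis gives a class-bijective map $Y\times\bn\to Z\times\bn$ that scales the measure by a constant. The preimage of $Z\times\{1\}$ has finite measure and meets almost every class. The action of $\Gamma$ lifts uniquely to this preimage. The lifted action is free and measure preserving, and its orbits are the classes of the restricted relation. Now apply Fact~\ref{fact:kkr}.
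\end{proof}

\section{Tables and states}\label{sec:tables}

Fix a compact similarity structure, with group $G$, and choose a ball $C_i$ of each type $i$. Fix also a partition $\cp^*$ of the form $\cp_n$, so that $\cp^*$ is $K$-invariant. A partition is \emph{admissible} if it is equal to or coarser than $\cp^*$. Let $I$ be the finite set of types of the balls above $\cp^*$, and let $n_i$ be the number of children of $C_i$. Let $N$ be a prime larger than $2$ and than all $n_i$, $i\in I$. The elements of $\bz/N$ are called \emph{names}.

\subsection{Carets and merging}

A \emph{frame} on a ball $B$ of type $i$ is an element $\varphi_B\in\Sim(B,C_i)$. A \emph{marking} of a family of disjoint balls gives each ball a name and a frame. Suppose that a map $s$ carries each ball of one family onto a ball of another by an element of $\Sim$. A marking of the second family then \emph{pulls back} to the first: $B$ receives the name of $sB$ and the frame $\varphi_{sB}\circ s$.

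For $i\in I$, consider the markings of the children of $C_i$ in which the names are distinct. The group $K_{C_i}$ acts on these by pulling back. The action is free, since an element that fixes the names preserves each child, and if it also fixes the frames it is the identity. There are finitely many orbits, by Definition~\ref{def:sim}(3). Choose one marking from each orbit, and call the chosen markings the \emph{carets of type $i$}. The \emph{sum} of a caret is the sum of its names.

Permutations of $\bz/N$ commute with the action of $K_{C_i}$, so every $n_i$-element set of names belongs to the same number of carets. Translating the names by $c$ adds $n_ic$ to the sum, so every name is the sum of the same number of carets of type $i$.

\begin{definition}
A \emph{table} assigns to each pair $(i,a)\in I\times\bz/N$ a \emph{stack}, that is, a finite sequence of carets of type $i$ and sum $a$. The \emph{size} of the table is the vector $t\in\bz^I$ whose entry $t_i$ is the total number of carets of type $i$ in it.

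A \emph{state over} an admissible partition $\cp$ is a marking of $\cp$ together with a table. It is \emph{generic} if distinct subsets of $\cp$ have distinct sums of names. The set of generic states over $\cp$ is denoted $M(\cp)$.
\end{definition}

Suppose that the children of a ball $B$ of type $i$ belong to $\cp$, and take a generic state over $\cp$. There are a unique caret $\xi$ and a unique frame $\varphi$ on $B$ such that the marking of the children is the pull-back of $\xi$ by $\varphi$. Let $a$ be the sum of $\xi$. To \emph{merge at $B$}, replace the children by $B$, give $B$ the name $a$ and the frame $\varphi$, and put $\xi$ on top of the stack $(i,a)$. The result is again generic. The operation is undone by \emph{splitting $B$}, which removes the top caret of that stack and pulls it back by the frame of $B$.

\begin{lemma}\label{lem:merge}
If $\cp'$ is coarser than the admissible partition $\cp$, then merging defines an injection $M(\cp)\to M(\cp')$ that does not depend on the order of the merges. The balls in and above $\cp$ all receive different names.
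\end{lemma}

\begin{proof}
The name of a ball above $\cp$ is the sum of the names of the members of $\cp$ that it contains. These sums are distinct, so different merges use different stacks. The caret and frame produced at a ball depend only on the marking below that ball. Hence the order is irrelevant. The map is injective because splitting undoes it.
\end{proof}

From now on, every $M(\cp)$ is regarded as a subset of $\widetilde M=M(\{X\})$.

\subsection{Transport by local similarities}

Suppose that $\cp$ is adapted to $g\in G$ and that $\cp$ and $g\cp$ are admissible. Pulling back the marking by $g$, and keeping the table, gives a bijection
$$M(g\cp)\to M(\cp),\qquad p\mapsto p\cdot g.$$

\begin{lemma}[Transport]\label{lem:transport}
\begin{enumerate}
\item The point $p\cdot g\in\widetilde M$ does not depend on the partition used to define it.
\item Suppose that $\cp$ is adapted to $h$, that $h\cp$ is adapted to $g$, and that $\cp$, $h\cp$ and $gh\cp$ are admissible. Then $(p\cdot g)\cdot h=p\cdot gh$ for all $p\in M(gh\cp)$.
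\item As states over $\{X\}$, the sizes of $p\cdot g$ and $p$ differ by a vector $z(g)\in\bz^I$ that depends only on $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B$ be a ball with $g|B\in\Sim(B,gB)$ whose children belong to $\cp$. Merging at $gB$ before pulling back produces the same caret as merging at $B$ afterwards, and the two frames differ by $g|B$. So $p\cdot g$ is unchanged if $\cp$ is replaced by a coarser adapted partition. Any two adapted partitions have a common adapted coarsening, formed by the maximal members of their union.

(2) Pull-backs compose.

(3) The entry $z(g)_i$ is the number of balls of type $i$ above $\cp$ minus the number above $g\cp$. By the argument for (1), this does not depend on $\cp$.
\end{proof}

Taking $\cp=\{X\}$, we see that $K$ acts freely on $\widetilde M$ by changing the frame of $X$. A $K$-orbit is specified by a non-zero name and a table. Give $\widetilde M$ the topology in which each orbit is an open copy of $K$, and give each orbit its Haar measure of volume $1$. Since $\cp^*$ is $K$-invariant, Lemma~\ref{lem:transport}(1) shows that $M(\cp^*)$ is a union of orbits.

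\begin{lemma}[Most states can be split]\label{lem:most}
There is a constant $c$, independent of $N$, with the following property. If $t_i\geq N^3$ for all $i\in I$, then $M(\cp^*)$ contains a proportion at least $1-c/N$ of the orbits of size $t$.
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Fix the frame and the non-zero name of $X$, and choose a table of size $t$ uniformly at random.

All stacks of type $i$ have the same number of possible entries. Their lengths are therefore uniformly distributed among the ways of writing $t_i$ as an ordered sum of $N$ non-negative integers. A given stack is empty with probability $(N-1)/(t_i+N-1)\leq N^{-2}$. So, outside an event of probability $|I|/N$, no stack is empty. Condition on the lengths, and assume that they are all positive. The entries of the stacks are then independent and uniform.

Split the balls above $\cp^*$ one at a time. Suppose that the state is still generic and that a ball with name $a$ is to be split. Its stack has not been used before, by Lemma~\ref{lem:merge}. So the new names form a uniformly distributed set of $n\geq2$ distinct names with sum $a$.

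Genericity can fail only through a non-trivial linear relation among the names, with coefficients in $\{-1,0,1\}$. There are at most $3^{|\cp^*|}$ such relations. If the coefficients of the new names are all equal, the relation reduces to one among the old names, and so it does not hold. Otherwise it is a non-constant affine equation on the hyperplane $x_1+\dots+x_n=a$, and it holds at a proportion $1/N$ of the points of that hyperplane. For large $N$, at least half of these points have distinct coordinates. Hence each split fails with probability at most $2\cdot3^{|\cp^*|}/N$, and there are fewer than $|\cp^*|$ splits.
\end{proof}

\section{The sofic approximations}\label{sec:sofic}

\begin{proof}[Proof of Theorem~\ref{thm:sofic}]
Items (2) and (3) follow from item (1), Lemma~\ref{lem:top} and Example~\ref{ex:main}. In item (1), only the implication from unimodularity to soficity needs proof. So let $G$ be unimodular, and let $U$ and $\epsilon$ be given.

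\medskip\noindent\emph{Step 1: the choice of $\cp^*$.}
Choose a compact open set $Q=Q^{-1}=KQK$ containing $U$ and $K$, and write $Q=g_1K\cup\dots\cup g_lK$. Choose $n$ so that $\cp_n$ is adapted to each $g_j$. Then $\cp_n$ is adapted to every $g\in Q$, and $g\cp_n$ is one of the partitions $g_j\cp_n$. Let $\cp^*=\cp_{n'}$ refine all of these, and use the notation of Section~\ref{sec:tables}.

For $p\in M(\cp^*)$ and $g\in Q$, the point $p\cdot g$ is defined and lies in $M(\cp_n)$. Lemma~\ref{lem:transport}(2), applied to the partition $h^{-1}\cp_n$, gives
\begin{equation}\label{eq:comp}
(p\cdot g)\cdot h=p\cdot gh\qquad(p\in M(\cp^*),\ g,h\in Q).
\end{equation}

\medskip\noindent\emph{Step 2: injectivity.}
Suppose that $p\in M(\cp^*)$ and $p\cdot g=p\cdot g'$ with $g,g'\in Q$. By Lemma~\ref{lem:merge}, the two pulled-back states over $\cp_n$ are equal. Thus, for each $B\in\cp_n$, the balls $gB$ and $g'B$ have the same name in $p$. The same lemma shows that $gB=g'B$. The pulled-back frames on $B$ also agree, so $g|B=g'|B$. Hence $g=g'$.

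\medskip\noindent\emph{Step 3: volumes.}
For $g\in Q$, the map $p\mapsto p\cdot g$ is injective on $M(\cp^*)$. By (\ref{eq:comp}),
$$(p\cdot k)\cdot g=(p\cdot g)\cdot g^{-1}kg\qquad(k\in K\cap gKg^{-1}).$$
Since $G$ is unimodular, this map preserves volume. Let $v(t)$ be the volume of the set of points of $\widetilde M$ of size $t$. Lemma~\ref{lem:most} gives
\begin{equation}\label{eq:vol}
v(t+z(g))\geq(1-c/N)\,v(t)\qquad\text{if $g\in Q$ and all $t_i\geq N^3$.}
\end{equation}

The set $Z=z(Q)$ is finite and symmetric, and it does not depend on $N$. In the abelian group generated by $Z$, choose a finite set $\Phi$ such that $u+Z\subseteq\Phi$ for all but $\epsilon|\Phi|/2$ of the elements $u\in\Phi$. Let $t^0$ be the vector with all entries $2N^3$. Any two points of $\Phi$ are joined by a fixed finite chain of steps from $Z$. So (\ref{eq:vol}) shows that $v(t)/v(t')\to1$ as $N\to\infty$, uniformly for $t,t'\in t^0+\Phi$.

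\medskip\noindent\emph{Step 4: the local $G$-space.}
Let $M\subseteq\widetilde M$ be the set of points whose size lies in $t^0+\Phi$. It is a finite union of $K$-orbits. Put $M^*=M\cap M(\cp^*)$. We now retain the product $p\cdot g$ in only two cases: when $g\in K$, and when $g\in Q$ and both $p$ and $p\cdot g$ lie in $M^*$.

Axioms (1), (2) and (4) are clear. Axiom (3) is clear if $g,h\in K$. In every other case where both sides are defined, $p$ lies in $M^*$, and (\ref{eq:comp}) applies. By (\ref{eq:comp}) again, whether $(p\cdot k)\cdot g$ is defined depends only on $p$ and the coset $kgK$, and its value is $p\cdot kg$. So the domain is open and the map is continuous. Thus $M$ is a local $G$-space.

Call $p\in M^*$ \emph{good} if $p\cdot g_j\in M^*$ for $j=1,\dots,l$. For good $p$, the product $p\cdot g$ is defined and lies in $M^*$ for all $g\in Q$. The map $g\mapsto p\cdot g$ is injective on $Q$ by Step 2, and it takes each coset $g_jK$ homeomorphically onto a $K$-orbit. If $g,h,gh\in Q$, then $(p\cdot g)\cdot h$ is also defined. Hence $p\in M[U]$.

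A point $p$ can fail to be good in three ways.
\begin{itemize}
\item Its size is $t^0+u$ with $u+Z\not\subseteq\Phi$. By Step 3, such points have proportion at most $\epsilon/2+o(1)$.
\item It lies outside $M^*$. By Lemma~\ref{lem:most}, such points have proportion at most $c/N$.
\item It lies in $M^*$, but $p\cdot g_j\in M\setminus M^*$ for some $j$. Since transport preserves volume, such points have proportion at most $lc/N$.
\end{itemize}
For large $N$, the total is less than $\epsilon$.
\end{proof}

\section{Registers}\label{sec:reg}

We turn to Theorem~\ref{thm:me}. This section constructs free p.m.p. actions and describes their orbits combinatorially. The construction is separate from that of Section~\ref{sec:tables}, and the word ``caret'' is reused for the analogous object. Let $A=\br/\bz$, with Lebesgue measure and with the linear order of $[0,1)$. Fix $d\geq2$ and $r,q\geq1$.

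\subsection{Registers and their forests}

\begin{definition}
A \emph{caret} is a $(d-1)$-tuple of distinct elements of $A$, together with a \emph{color} in $[q]$. A \emph{register} consists of a countable set of \emph{points} in $A$, an $r$-tuple of distinct points called \emph{roots}, and a \emph{list} for each point. A list is an infinite sequence of carets whose entries are points. We require that:
\begin{enumerate}
\item the roots occur in no caret, and each other point occurs exactly once among all the lists;
\item each point can be reached from a root by passing finitely many times from a point to a point in its list.
\end{enumerate}
Two sequences have a \emph{common tail} if they become equal after finite initial segments, possibly of different lengths, are deleted. Two registers are \emph{equivalent} if they have the same points, the two lists of each point have a common tail, and these lists are equal for all but finitely many points.
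\end{definition}

A register determines a forest of $r$ infinite $d$-ary trees. Its vertices are the pairs $(a,j)$, where $a$ is a point and $j\geq0$. The children of $(a,j)$ are $(a,j+1)$ and the vertices $(b,0)$, for $b$ in the $(j+1)$st caret of $a$.

The \emph{shape} of $(a,j)$ consists of the point $a$, its list with the first $j$ carets deleted, and the lists of all points that can be reached from what remains. Different vertices have different shapes. A \emph{cut} is a set of vertices that meets each ray from a root exactly once.

\begin{lemma}\label{lem:cut}
Two registers are equivalent if and only if their forests have cuts with the same set of shapes.
\end{lemma}

\begin{proof}
Only finitely many vertices lie in or above a cut. This gives the ``if'' part.

Conversely, suppose that the registers are equivalent. There are finitely many vertices $(a,j)$ such that $a$ has different lists in the two registers and $j$ is at most the length of the deleted initial segment. Apart from these and their ancestors, every vertex of either forest has a shape that occurs in the other. A shape determines the shapes of its children. So the maximal common shapes form a cut in each forest.
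\end{proof}

Let $(\nu_a)_{a\in A}$ be a Borel family of probability measures on carets, under which each entry has a non-atomic law. It defines a random register. The roots are independent and uniform, and each point $a$, independently, receives a list of independent carets with law $\nu_a$. Equivalence of such registers will be called a \emph{register relation}. We need two examples.

\begin{example}[The plain relation $\cv(d,r)$]\label{ex:plain}
Take $q=1$, and let $\nu_a$ be the uniform measure on $A^{d-1}$. The forest of a register is then ordered, and it can be identified with the forest of balls in the $r$ pieces of $X_{d,r}$. Thus a register is a labelling of these balls in which each ball has the label of its first child. The labels on any cut are independent and uniform.

The group $V_{d,r}$ acts by transporting the labels of small balls. The action preserves the measure. It is free, because disjoint balls have different labels and every non-trivial element moves some small ball off itself. By Lemma~\ref{lem:cut}, its orbit relation is the register relation, which we call $\cv(d,r)$.

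A list may be read as a sequence of points. Having a common tail then includes the requirement that the lengths of the deleted initial segments are congruent modulo $d-1$.
\end{example}

\begin{example}[The symmetric relation $\cs(d,r,q)$]
Given $d$ distinct elements of the circle $A$, their \emph{winner} is the one at which the longest complementary arc begins. Ties, which form a null set, are broken by the order of $[0,1)$. This rule is symmetric and commutes almost everywhere with rotations. So the winner of $d$ independent uniform elements is uniform.

Let $\nu_a$ be the conditional law, given that the winner is $a$, of the other $d-1$ elements in increasing order, together with an independent uniform color. The resulting register relation is $\cs(d,r,q)$.
\end{example}

\subsection{Actions of local similarity groups}

\begin{proposition}\label{prop:action}
Let $G$ be the group of a homogeneous compact similarity structure. Let $r=|\cp_0|$, and let $d$ be the number of children of a member of $\cp_0$.
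\begin{enumerate}
\item $G$ has a free p.m.p. action with a cross-section relation that is an extension of $\cs(d,r,q)$, for some $q$.
\item $\cs(d,r,d!)$ is the orbit relation of a free p.m.p. action of $V_{d,r}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider only the balls contained in members of $\cp_0$. Let $\Omega$ be the space of labellings of these balls by elements of $A$ in which the label of each ball is the winner among the labels of its children. There is a unique probability measure on $\Omega$ for which the labels on each partition refining $\cp_0$ are independent and uniform. Almost surely, disjoint balls have different labels, and we discard the remaining labellings.

An element $g\in G$ acts by transporting the labels in and below a fine adapted partition and filling in the other labels by the winner rule. As the rule is symmetric, the result does not depend on the partition. The action preserves the measure, and it is free for the reason given in Example~\ref{ex:plain}.

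Let $C\in\cp_0$, let $\Omega_C$ be the space of labellings of the sub-balls of $C$, and put $Y=\Omega_C/K_C$. A labelling $\omega\in\Omega$ gives each ball $B$ a \emph{class} $y(B)\in Y$, by transporting the labels inside $B$ to $C$ with any element of $\Sim(B,C)$. Then $\Omega/K_{\cp_0}=Y^r$. Two labellings are in the same $G$-orbit exactly when they have partitions carrying the same set of classes.

Identify each child of $C$ with $C$ by an element of $\Sim$. This identifies $\Omega_C$ with $\Omega_C^d$, and $K_C$ with a subgroup of $K_C\wr\Sym(d)$. By Definition~\ref{def:sim}(3), this subgroup has finite index $q$. The wreath product acts freely and preserves the measure. Hence there is a measure preserving bijection
\begin{equation}\label{eq:split}
Y\longrightarrow(Y^d/\Sym(d))\times[q]
\end{equation}
whose first coordinate sends the class of a ball to the set of classes of its children. Call the second coordinate the color of the ball.

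Each label $a$ that occurs in $\omega$ is carried by a descending ray of balls. For each ball on this ray, form a caret from the labels of its other $d-1$ children and its color. These carets form the list of $a$. This gives a register that depends only on $K_{\cp_0}\omega$. By iterating (\ref{eq:split}), the colors are independent, uniform and independent of the unordered labelled forest. So the register has the law defining $\cs(d,r,q)$.

By Lemma~\ref{lem:cut}, equivalent elements of $Y^r$ have equivalent registers. Conversely, let $y\in Y^r$ have register $x$, and let $x'$ be equivalent to $x$. Choose cuts with the same shapes, and transfer the classes of $y$ from the cut of $x$ to the cut of $x'$. Then use the inverse of (\ref{eq:split}), with the colors of $x'$, to fill in the classes above the cut. This produces an element $y'$ equivalent to $y$ with register $x'$. It is the only one. Indeed, any such element has the same classes as $y$ on a sufficiently deep cut, and these classes are located by their shapes. So the map to registers is an extension.

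(2) For $V_{d,r}$, the group $K_C$ is trivial and $q=d!$. Take the color of a ball to be the order pattern of the labels of its children. The register then determines the labelling, so the extension is an isomorphism.
\end{proof}

\section{Stable isomorphisms between register relations}\label{sec:flex}

\subsection{Lamps}

Let $\cR$ be a register relation, and let $L$ be a probability space with a p.m.p. relation. Give each point of a random register an independent element of $L$, called its \emph{lamp}. Two such objects are \emph{equivalent} if their registers are equivalent, their lamps are equivalent at every point, and their lamps are equal at all but finitely many points. Denote this relation by $\cR[L]$.

\begin{lemma}[Absorption of lamps]\label{lem:absorb}
If the relation on $L$ is ergodic and hyperfinite, or is the full relation on a finite set with uniform measure, then $\cR[L]$ is isomorphic to $\cR$.
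\end{lemma}

\begin{proof}
Let $L_0=\{0,1\}^\bn$, with the uniform product measure and the relation of agreement in all but finitely many coordinates. We construct an isomorphism $\cR[L_0]\to\cR$ that only permutes the carets within each list.

Choose Borel maps $u_a$ from the space of carets to $(0,1]$ that carry $\nu_a$ to Lebesgue measure, and that depend on $a$ in a Borel way. A caret $\xi$ in the list of $a$ has \emph{level} $j\in\bn$ if $2^{-j}<u_a(\xi)\leq2^{1-j}$. A \emph{$j$-pair} is a maximal run of consecutive carets of level $j$ that has length exactly two. Its \emph{sign} is $0$ or $1$, according as $u_a$ increases or decreases along it.

Almost surely, every list has infinitely many $j$-pairs for every $j$. Exchanging the two carets of a pair does not alter the sequence of levels. Given the list up to such exchanges, the signs are independent fair bits.

Suppose that $a$ has lamp $x=(x_j)$, and that the successive $j$-pairs in its list have signs $s_{j,1},s_{j,2},\dots$. Exchange carets within pairs so that these signs become
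$$x_j,\ s_{j,1},\ s_{j,2},\ \dots,$$
and discard the lamp. For each $a$, this is a measure preserving bijection from pairs (lamp, list) to lists. Applying it at all points gives a measure preserving bijection between the spaces of $\cR[L_0]$ and $\cR$.

A point with the same list and the same lamp in two inputs has the same list in the two outputs, and conversely. Suppose next that its two lists have a common tail and that its two lamps are equivalent. For all but finitely many $j$, the lamps have the same $j$th coordinate, and every $j$-pair of either list is a $j$-pair of both lists, lying in the common tail. For these $j$, the new signs agree. For each remaining $j$, the new signs of corresponding pairs agree from some place on. So the output lists have a common tail. The same argument, with the signs shifted back, applies to the inverse map. Hence $\cR[L_0]\cong\cR$.

Since the set of points is unchanged, other lamps can be carried along, and we also get $\cR[L\times L_0]\cong\cR[L]$. By Dye's theorem, $L\times L_0\cong L_0$. Therefore
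$$\cR[L]\cong\cR[L\times L_0]\cong\cR[L_0]\cong\cR.\qedhere$$
\end{proof}

\subsection{Changing the number of colors}

\begin{proposition}\label{prop:colors}
$\cs(d,r,q)$ is stably isomorphic to $\cs(d,r,1)$.
\end{proposition}

\begin{proof}
Let $L_0$ be as above, and let $L_1\subseteq L_0$ have measure $q^{-1/(d-1)}$. Give $L_1$ the restricted relation and the normalized measure. The product relation on $L_0^{d-1}$ is ergodic, and $L_1^{d-1}$ has measure $1/q$ in $L_0^{d-1}$. By Fact~\ref{fact:dye}(1), there is a measure preserving bijection
$$\gamma\colon[q]\times L_1^{d-1}\longrightarrow L_0^{d-1}$$
that sends each $L_1$-coordinate to an equivalent element of $L_0$.

Start with a register with $q$ colors and with lamps in $L_1$. For each caret, apply $\gamma$ to its color and to the lamps of its $d-1$ points. Use the result as the new lamps of those points, and forget the color. Every point other than a root lies in exactly one caret. So this is a measure preserving bijection onto the set of uncolored registers with lamps in $L_0$ whose roots have lamps in $L_1$, with its normalized measure.

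Each new lamp is equivalent to the old one. Two equivalent uncolored registers have all but finitely many carets in common. On a common caret, the colors and old lamps agree if and only if the new lamps agree. Thus the bijection preserves equivalence in both directions.

It follows that $\cs(d,r,q)[L_1]$ is isomorphic to a restriction of $\cs(d,r,1)[L_0]$. The restricting set meets almost every class, since the lamps of the roots can be changed within their classes. Apply Lemma~\ref{lem:absorb} to both sides.
\end{proof}

\subsection{Changing the degree}

\begin{proposition}\label{prop:degree}
Let $m=d-1$ and $1\leq r\leq m$. Thompson's group $V$ has a free p.m.p. action whose orbit relation is stably isomorphic to $\cv(d,r)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the action.}
Consider the finitely additive $\bz/m$-valued functions $\kappa$ on the clopen subsets of the binary Cantor set that have total value $r$. They form a coset in a compact group, and $V$ preserves the Haar measure on this coset. Take the product with the free action of Example~\ref{ex:plain}, for $V=V_{2,1}$.

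An element of the product is a binary register, whose lists are sequences of points, together with $\kappa$. Define the \emph{weight} $k(a)\in[m]$ of a point by $k(a)\equiv\kappa(a,0)$. The root has weight $r$. The other weights are independent, uniform and independent of the labels, and they determine $\kappa$. If $a$ has list $b_1,b_2,\dots$, then
\begin{equation}\label{eq:kappa}
\kappa(a,j)\equiv k(a)-k(b_1)-\dots-k(b_j)\pmod m.
\end{equation}
Two weighted registers are in the same $V$-orbit exactly when three conditions hold:
\begin{enumerate}
\item[(a)] the registers are equivalent;
\item[(b)] the weights agree at all but finitely many points;
\item[(c)] for each point, the values (\ref{eq:kappa}) agree at corresponding places far down the common tail.
\end{enumerate}

\medskip\noindent\emph{Step 2: extraction.}
The finitary permutations of $\bn$ act ergodically on $[m]^\bn$, by the Hewitt--Savage zero-one law. By Fact~\ref{fact:dye}(1), for each $\delta\in[m]$ there is a measure preserving bijection from $\{s:s_1=\delta\}$ onto $\{s:s_1=1\}$ that is given piecewise by finitary permutations. Fix these bijections and permutations.

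Consider a list whose sequence of weights is $s$. To \emph{extract} a point from it, record the \emph{digit} $\delta=s_1$, apply the corresponding permutation to the list, and remove the first entry. That entry has weight $1$. The map
$$s\longmapsto(\text{digit},\ \text{remaining sequence of weights})$$
is a measure preserving bijection $[m]^\bn\to[m]\times[m]^\bn$. In particular, an extraction can be undone if its digit and its extracted point are known.

\medskip\noindent\emph{Step 3: the new register.}
From the list of each point $a$, extract $k(a)-1$ points in succession. Nothing is extracted from the list of an extracted point, since its weight is $1$. The \emph{block} of a non-extracted point $b$ consists of $b$ followed by the points extracted from its list, so it has length $k(b)$. Give $b$ the lamp $k(b)$, and give each extracted point its digit as a lamp.

The new list of $a$ is the concatenation of the blocks of the points that remain in its old list. The new roots are the $r$ points in the block of the old root.

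The first lamp of a block is the length of that block. So a new list can be parsed into blocks by reading its lamps from the beginning. This recovers the weights and digits, and then the old register. By Step 2, the digits and the remaining weights are all independent and uniform. The lamps are therefore independent and uniform in $[m]$, except that the first root has lamp $r$. The rearrangement depends only on the weights, so the labels are still independent and uniform.

Read the new lists in groups of $m$. We have obtained a measure preserving bijection onto the subset of the space of $\cv(d,r)[[m]]$ where the first root has lamp $r$. This subset meets every class.

\medskip\noindent\emph{Step 4: comparison of the relations.}
Let $a$ have old list $b_1,b_2,\dots$, and take $j$ beyond the positions moved by its extractions. The number of entries before $b_{j+1}$ in the new list is
\begin{equation}\label{eq:lag}
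k(b_1)+\dots+k(b_j)-(k(a)-1)\equiv1-\kappa(a,j)\pmod m.
\end{equation}

Suppose that two weighted registers satisfy (a) and (b). The block of a point and its lamps depend only on the weight and list of that point, on the weights in that list, and on whether the point is extracted. Hence all but finitely many points have the same new list and the same lamp. Also, the two new lists of every point have a common tail as sequences of points. By (\ref{eq:lag}), the deleted initial segments have congruent lengths modulo $m$ exactly when (c) holds. So weighted registers in one $V$-orbit have equivalent images.

Conversely, suppose that two images are equivalent. For all but finitely many points, the two new lists and their lamps are equal, and so they are parsed in the same way. For each remaining point, the new lists have a common tail with equal lamps. Almost surely, this tail contains a run of $m$ consecutive lamps equal to $1$. A block in progress at the start of the run ends within the run, and each later $1$ in the run is a block by itself. So both parsings have a block boundary at the end of the run, and they agree from there on.

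Consequently, all but finitely many blocks occur in both registers, with the same lamps. Undoing the extractions at a point changes only a finite initial segment of its sequence of remaining points, and it does not affect the parsing of any list. This gives (a) and (b). Then (c) follows from (\ref{eq:lag}).

The orbit relation of $V$ is thus stably isomorphic to $\cv(d,r)[[m]]$. By Lemma~\ref{lem:absorb}, the latter is isomorphic to $\cv(d,r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:me}]
Let $G$ be the group of a homogeneous structure. It is unimodular by Lemma~\ref{lem:top}. By Proposition~\ref{prop:action}(1), one of its cross-section relations is an extension of some $\cs(d,r,q)$. By Proposition~\ref{prop:colors}, this relation is stably isomorphic to $\cs(d,r,d!)$, which is an orbit relation of $V_{d,r}$ by Proposition~\ref{prop:action}(2). Lemma~\ref{lem:lift} shows that $G$ is measure equivalent to $V_{d,r}$.

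Without changing the isomorphism class of $V_{d,r}$, we may assume that $1\leq r\leq d-1$. Then Example~\ref{ex:plain}, Proposition~\ref{prop:degree} and Fact~\ref{fact:kkr} show that $V_{d,r}$ is measure equivalent to $V$. The groups listed in the theorem are covered by Example~\ref{ex:main}.
\end{proof}

\section{Miscellanea}

\subsection{Embeddable von Neumann algebras}

Let $L(G)$ be the group von Neumann algebra, and let $p_K\in L(G)$ be the projection given by averaging over $K$. Normalize Haar measure so that $K$ has measure $1$. If $G$ is unimodular, then $p_KL(G)p_K$ is generated by the compactly supported $K$-bi-invariant functions $f$, and it has the faithful normal trace $f\mapsto f(1)$.

\begin{corollary}\label{cor:connes}
If $G$ is the group of a compact similarity structure and is unimodular, then $p_KL(G)p_K$ has a trace preserving embedding in a tracial ultraproduct of matrix algebras. In particular, this holds for the Neretin groups.
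\end{corollary}

\begin{proof}
Take the spaces $M$ of Section~\ref{sec:sofic}, for sets $Q$ exhausting $G$ and for $\epsilon\to0$. On the finite-dimensional space $\ell^2(M/K)$, define
$$(T_f\xi)(p)=\int f(g)\,\xi(p\cdot g)\,dg,$$
where the integral is over those $g$ for which $p\cdot g$ is defined. Transport preserves volume and has a symmetric domain, so $\|T_f\|\leq\|f\|_1$ and $T_f^*=T_{f^*}$.

Once $Q$ is large, the matrices $T_fT_{f'}$ and $T_{f*f'}$ have the same row at every good orbit. By Step 2 of Section~\ref{sec:sofic}, the diagonal entry of $T_f$ at a good orbit is $f(1)$. The proportion of good orbits tends to $1$. Hence $f\mapsto(T_f)$ is a trace preserving $*$-homomorphism into the ultraproduct, and it extends to the von Neumann algebra.
\end{proof}

\subsection{The hypotheses}

\begin{example}
The group $LS(X)$ need not be unimodular. Let $B_1$ be a ball whose children are one isolated point and a scaled copy of $B_1$. Let $B_2$ be a ball whose children are two isolated points and a scaled copy of $B_2$. Let $X$ have children $B_1$ and $B_2$. Then $K=Isom(X)$ is an infinite product of groups of order two, acting on $B_2$.

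There is a local similarity that shifts $B_1$ outward by two steps, shifts $B_2$ inward by one step, and sends the two points released from $B_1$ to the two vacant points of $B_2$. It conjugates $K$ onto a subgroup of index two. Thus $LS(X)$ is not unimodular, and so it is not sofic.
\end{example}

\begin{remark}
Theorem~\ref{thm:sofic} allows balls of any number of types, whereas the proof of Theorem~\ref{thm:me} uses homogeneity in (\ref{eq:split}). We have not determined the measure equivalence classes of the groups of structures with several types of small balls.
\end{remark}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BCGM} U. Bader, P.-E. Caprace, T. Gelander and S. Mozes, \emph{Simple groups without lattices}, Bull. Lond. Math. Soc. 44 (2012).

\bibitem{BFS} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013).

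\bibitem{BoB} L. Bowen and P. Burton, \emph{Locally compact sofic groups}, Israel J. Math. 251 (2022).

\bibitem{CDM} P.-E. Caprace and T. De Medts, \emph{Simple locally compact groups acting on trees and their germs of automorphisms}, Transform. Groups 16 (2011).

\bibitem{CJM} M. Chaudkhari, K. Juschenko and K. Muliarchyk, \emph{Thompson's groups are sofic}, arXiv:2610.25415.

\bibitem{Hig} G. Higman, \emph{Finitely presented infinite simple groups}, Notes on Pure Mathematics 8, Australian National University, 1974.

\bibitem{Hug} B. Hughes, \emph{Trees, ultrametrics, and noncommutative geometry}, Pure Appl. Math. Q. 8 (2012).

\bibitem{Hug2} B. Hughes, \emph{Local similarities and the Haagerup property}, with an appendix by D. Farley, Groups Geom. Dyn. 3 (2009).

\bibitem{KeM} A. S. Kechris and B. D. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.

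\bibitem{KKR} J. Koivisto, D. Kyed and S. Raum, \emph{Measure equivalence and coarse equivalence for unimodular locally compact groups}, Groups Geom. Dyn. 15 (2021).

\bibitem{LeB} A. Le Boudec, \emph{Compact presentability of tree almost automorphism groups}, Ann. Inst. Fourier 67 (2017).

\bibitem{Mor} B. Morando, \emph{The regular representation of Neretin groups is factorial}, arXiv:2506.24029.

\bibitem{Zhe} T. Zheng, \emph{Neretin groups admit no non-trivial invariant random subgroups}, arXiv:1905.07605.

\end{thebibliography}
}

\end{document}
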